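\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.15in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[equation]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\kk}{\Bbbk}
\newcommand{\EE}{\mathcal E}
\newcommand{\mm}{\mathfrak m}
\newcommand{\HH}{\widehat H}
\newcommand{\til}{\widetilde}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ext}{Ext}

\begin{document}
\title{The Hill--Hopkins--Ravenel gap conjecture at the prime three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The gap theorem is the vanishing statement behind the solution of the Kervaire invariant problem at the prime $2$. Hill, Hopkins, and Ravenel conjectured an analogue at the prime $3$: the fixed points of $C_9$ on (four-periodic) Lubin--Tate theory of height $6$ have no homotopy in degree $-2$. We prove this conjecture, and show that the gap consists of exactly the degrees $-2$ and $-3$. In place of the slice spectral sequence of a Real bordism spectrum, we use two multiplicative towers built from Tate constructions. The same computation gives the conjectured period $972$.
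\end{abstract}
\maketitle

\section{Introduction}

A basic way to show that a class in the Adams spectral sequence supports a differential is to map it to a multiplicative spectral sequence whose abutment is known to vanish. This is how Hill, Hopkins, and Ravenel \cite{HHR} treat the Kervaire classes at the prime $2$. They construct a periodic ring spectrum that detects these classes, and their \emph{gap theorem} says that its homotopy in degree $-2$ is zero. The gap theorem comes from the slice filtration of a norm of the Real bordism spectrum.

In \cite{HHRodd} the same authors proposed an analogue at the prime $3$, using the group $C_9$, height $6$, and period $972$. Their argument was conditional on a $3$-primary version of Real bordism. Belmont and Ray \cite{BR} formulate the proposal as a conjecture about Lubin--Tate theory with three parts: detection, periodicity, and the gap. They prove detection. They also compute the $E_2$-page of the homotopy fixed point spectral sequence in positive filtration, assuming a conjectural description of the group action. Our main result is the gap.

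Let $\Gamma$ be a formal group of height $6$ over a perfect field $\kk$ of characteristic $3$, and let $G\subseteq\Aut(\Gamma)$ be cyclic of order $9$. Write $E(\kk,\Gamma)$ for the Lubin--Tate spectrum, and let
$$E=E(\kk,\Gamma)^{h\{\pm1\}}$$
be its summand with homotopy in degrees divisible by $4$.

\begin{thm}[Theorem \ref{thm:gap}]\label{thm:gap-intro}
We have
$$\pi_{-2}E^{hG}=0=\pi_{-3}E^{hG}.$$
If $\kk$ is algebraically closed, then $\pi_{-1}E^{hG}$ and $\pi_{-4}E^{hG}$ are nonzero.
\end{thm}

In particular the gap is shorter than at the prime $2$, where it includes degree $-1$. The remaining part of the conjecture is a by-product of the proof.

\begin{thm}[Theorem \ref{thm:period}]\label{thm:period-intro}
There is a unit in $\pi_{972}E^{hG}$.
\end{thm}

\begin{rmk}\label{rmk:sign}
The group $\{\pm1\}$ is omitted in \cite{BR}, but it is needed. The trace from $\pi_{2n}E(\kk,\Gamma)$ to its $G$-invariants is nonzero for every $n$, by linear independence of automorphisms, so every even homotopy group of $E(\kk,\Gamma)^{hG}$ is rationally nonzero. Nothing is lost for detection, since the unit map factors through $E^{hG}$.
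\end{rmk}

\subsection{Relation to earlier work}
The $3$-primary Kervaire problem itself was recently solved in a preprint by OpenAI \cite{OAI}, which shows that $b_j$ survives exactly for $j=0,2,3$. According to the account in \cite[\S9.4.5]{Xie}, that proof replaces the gap and periodicity theorems by a bound on the nilpotence of an Euler class. Our theorems give a second proof that $b_j$ dies for $j\geq4$, along the route of \cite{HHRodd} (Corollary \ref{cor:kervaire}); that statement is not new. We have one device in common with \cite{OAI}, namely that the norm of a coefficient of a coordinate change has trivial geometric fixed points.

For the group $C_p$ at height $p-1$, the fixed point spectral sequence is due to Hopkins and Miller; see \cite{Nave}. The pattern of differentials that we establish for $C_3$ at height $6$ was predicted by Hill, Hopkins, and Ravenel, and a conditional sketch by Hill is cited in \cite{BR}. Our model for the group action is in the spirit of the $2$-primary models of \cite{BHSZ}. The equivariant refinement of $\alpha_1$ in Lemma \ref{lem:alpha} is a form of a class studied by Wilson and by Hill; see \cite{HSW}. The tower in Section \ref{sec:statements} is a substitute for the localized slice spectral sequence of \cite{HHR,MSZ}.

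\subsection{Summary of setup and strategy}
All spectra are $3$-local. Let $g$ generate $G$, and put
$$\gamma=g^3,\qquad H=\langle\gamma\rangle,\qquad Q=G/H,\qquad \tr=1+\gamma+\gamma^2.$$
We consider the towers of ring spectra
$$E^w=\tau_{\geq4w}E,\qquad T^w=(E^w)^{tH},\qquad U^w=(\tau_{\geq w}T^w)^{tQ}.$$
The differentials in the spectral sequence of $T^\bullet$ force $\pi_nT^w$ to vanish in a band of slope $4/3$. This has two consequences. It identifies $\pi_nE^{hG}$ with $\pi_nU^0$ for $n=-2,-3$, and it makes the layers of $U^\bullet$ computable. Only two of those layers matter, and one family of differentials between them gives $\pi_*U^0=\kk[b^{\pm3}]$ with $|b|=-2$.

The sparseness of the first spectral sequence leaves open whether a certain differential hits a generator or a multiple of one. We settle this by a Toda bracket argument of the kind that underlies Moss' theorem \cite{Moss} and its extension to multiplicative towers by Belmont and Kong \cite{BK}.

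\subsection{Outline}
Section \ref{sec:towers} contains the general facts about towers, including the Toda bracket argument. In Section \ref{sec:setup} we determine the action of $G$ on $\pi_*E$. Section \ref{sec:H} treats the tower $T^\bullet$. In Section \ref{sec:statements} we compute $\pi_*U^0$ and prove the main theorems, and Section \ref{sec:applications} gives applications.

\section{The spectral sequence of a multiplicative tower}\label{sec:towers}

\subsection{Notation}
Let $\cdots\to T^{w+1}\to T^w\to\cdots$ be a filtered $E_\infty$-ring. Write $A_{n,w}=\pi_nT^w$; we call $n$ the \emph{stem} and $w$ the \emph{weight}. The structure maps are multiplication by an element $\tau\in A_{0,-1}$. Let $T^{w,k}$ be the cofiber of $T^{w+k}\to T^w$. As $w$ varies these form a filtered $E_\infty$-ring $T/\tau^k$. There is a multiplicative spectral sequence with
$$\EE_1^{n,w}=\pi_nT^{w,1},\qquad d_k:\EE_k^{n,w}\to\EE_k^{n-1,w+k}.$$
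Every $x\in A$ reduces to a permanent cycle $\bar x\in\EE_1$. This cycle is zero on $\EE_{k+1}$ if and only if $x$ is congruent modulo $\tau$ to an element killed by $\tau^k$.

\begin{lemma}\label{lem:torsion}
Suppose $\tau$ is nilpotent. Then every permanent cycle lifts to $A$. Every nonzero $x\in A$ has the form $\tau^jx'$, where $\bar x'$ is the target of a nonzero differential $d_k$ with $k>j$.
\end{lemma}
\begin{proof}
The boundary of a permanent cycle is divisible by all powers of $\tau$, so it is zero. For the second claim take $j$ maximal. If $\bar x'$ were zero on $\EE_{j+1}$, then $x'=x''+\tau x'''$ with $\tau^jx''=0$, contradicting maximality. It is zero on some later page because $x'$ is killed by a power of $\tau$.
\end{proof}

\subsection{A divisibility statement from Toda brackets}
In the next lemma, $z^2\omega$ is represented by $z$ times an element of the Toda bracket $\langle\tau^kc,\omega,\omega\rangle$, and a shuffle computes its differential.

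\begin{lemma}\label{lem:bracket}
Let $c\in A$ and $z\in\pi_*(T/\tau^k)$ have even stem, and let $\omega\in A$ have odd stem. Suppose that the boundary $\partial z\in A$ is congruent to $c\omega$ modulo $\tau^{k+1}$. Then $\bar z^2\bar\omega$ survives to $\EE_{2k}$, and $d_{2k}(\bar z^2\bar\omega)=\bar c^2\bar\xi$ for some $\xi\in A$.
\end{lemma}
\begin{proof}
We omit shifts and signs. Consider the cofiber sequence of $T/\tau^{2k+1}$-modules
\begin{equation}\label{eq:trunc}
T/\tau^{k+1}\xrightarrow{\tau^k}T/\tau^{2k+1}\to T/\tau^k,
\end{equation}
and call its boundary map $\partial'$. By hypothesis $\partial'z=c\omega$. Let $X$ be the cofiber of $\omega:T\to T$. The equation $\partial'z=c\omega$ yields a map of cofiber sequences, and hence a $T$-module map $h:X\to T/\tau^{2k+1}$. It is $\tau^kc$ on the bottom cell, and modulo $\tau^k$ it is the projection to the top cell followed by $z$.

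Since $\omega^2=0$, some $\epsilon\in\pi_*X$ projects to $\omega$ on the top cell. Then $\epsilon\omega$ comes from an element $\xi\in A$ on the bottom cell. So $e=h(\epsilon)$ reduces to $z\omega$ and satisfies $e\omega=\tau^kc\xi$. The class $ze\in\pi_*(T/\tau^k)$ lifts $\bar z^2\bar\omega$, and $\partial'(ze)=c\omega e=\tau^kc^2\xi$.
\end{proof}

\subsection{Norms and the Tate construction}\label{sec:norms}
Suppose a group $C=\langle\sigma\rangle$ of order $3$ acts on a filtered $E_\infty$-ring $R^\bullet$, and let $\rho_C$ be the real regular representation. The equivariant multiplication $(R^w)^{\otimes3}\to R^{3w}$ gives, for each $x\in\pi_nR^w$, an equivariant map
$$Nx:S^{n\rho_C}\to R^{3w}$$
with underlying class $x\cdot\sigma x\cdot\sigma^2x$. Composing the multiplication with the Tate diagonal \cite[\S III.1, \S III.3]{NS} gives a multiplicative map of towers
$$\varphi_C:R^w\to(R^{3w})^{tC}.$$
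The class $\varphi_C(x)$ is the image of the restriction of $Nx$ to $S^n$. The map $\varphi_C$ is natural for equivariant ring maps, such as $\sigma$ itself. Since $\sigma$ acts trivially on the Tate construction, we have $\varphi_C\circ\sigma\simeq\varphi_C$.

Two homotopy ring maps $f,f':BP\to R$ determine classes $t_i(f,f')\in\pi_*R$, the images of $t_i\in BP_*BP$.

\begin{lemma}\label{lem:t}
Let $\phi:R\to R'$ be a map of homotopy commutative ring spectra with $\phi f\simeq\phi f'$. Then $\phi(t_i(f,f'))=0$ for $i>0$.
\end{lemma}
\begin{proof}
The map $BP\otimes BP\to R'$ factors through the multiplication of $BP$, which kills $t_i$.
\end{proof}

We use two more facts about a bounded below spectrum $X$. If $Q$ acts on $X$ and each $\pi_nX$ is cohomologically trivial, then $X^{tQ}=0$, by convergence of the Postnikov tower \cite[Lemma I.2.6]{NS}. If $G$ acts on $X$, then $(X_{hH})^{tQ}=0$; this is the Tate orbit lemma \cite[Lemma I.2.1]{NS}.

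\section{Lubin--Tate setup}\label{sec:setup}

\subsection{A graded ring with $G$-action}
Let
$$B=\Z_3[r_i: i\in\Z/9]/(r_i+r_{i+3}+r_{i+6}),\qquad |r_i|=4,\qquad gr_i=r_{i+1},$$
and write $B_w$ for its part of degree $4w$. Let $\lambda$ be the real $2$-dimensional rotation representation of $H$, with Euler class $y\in H^2(H;\Z)$. An invariant element $x$ defines a class $[x]\in\HH^0$, and an element $x$ of trace zero defines a class $[x]\in\HH^{-1}$. For $i\in\Z/3$ put
$$\delta_i=y^4[r_ir_{i+3}r_{i+6}]\in\HH^8(H;B_3),\qquad a_i=y^2[r_i]\in\HH^3(H;B_1).$$

\begin{lemma}\label{lem:tateB}
We have $\HH^*(H;B)=\F_3[y^{\pm1},\delta_0,\delta_1,\delta_2]\otimes\Lambda(a_0,a_1,a_2)$. In particular $\HH^0(H;B_w)=0$ if $w\equiv1\pmod3$.
\end{lemma}
\begin{proof}
As an $H$-algebra, $B$ is a tensor product of three copies of $S=S'/(r_0+r_3+r_6)$, where $S'$ is the polynomial ring on $r_0,r_3,r_6$. The group $H$ permutes the monomials of $S'$ freely, apart from the powers of $n=r_0r_3r_6$. The exact sequences $0\to S'_{w-1}\to S'_w\to S_w\to0$ show that, in the stable module category, $S_{3d}=\Z_3n^d$, $S_{3d+1}=S_1n^d$, and $S_{3d+2}=0$. Moreover $S_1=\Z_3[H]/(\tr)$ is a shift of the unit of that category, with Tate cohomology generated by $[r_0]$. Now take tensor products.
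\end{proof}

\begin{prop}\label{prop:fgl}
There is a graded $3$-typical formal group law $F$ over $B$ and a strict isomorphism $\psi(x)=\sum^F_{n\geq0}t_nx^{3^n}$ from $g_*F$ to $F$ with $t_1=r_0$.
\end{prop}
\begin{proof}
By the standard formulas for $BP_*BP$ \cite[\S A2.1--2]{green}, it suffices to find $\ell_n\in B\otimes\Q$ and $v_n,t_n\in B$ of degree $2(3^n-1)$, with $\ell_0=t_0=1$ and $t_1=r_0$, such that for $n\geq1$
\begin{equation}\label{eq:logs}
3\ell_n=\sum_{0\leq i<n}\ell_iv_{n-i}^{3^i},\qquad g\ell_n=\sum_{0\leq i\leq n}\ell_it_{n-i}^{3^i},\qquad\tr\ell_n=0.
\end{equation}
The third condition is there to drive the induction. Suppose all three hold below $n$, and put
$$\ell'=\tfrac13\sum_{0<i<n}\ell_iv_{n-i}^{3^i},\qquad s=\sum_{0<i<n}\ell_it_{n-i}^{3^i},\qquad c=3(g\ell'-\ell'-s).$$
Let $F_0$ be the law with Hazewinkel generators $v_1,\dots,v_{n-1},0,0,\dots$. Let $F_{m+1}$ be the strictly isomorphic law over $B$ obtained from $F_m$ by the coordinate change with parameters $g^mt_1,\dots,g^mt_{n-1},0,0,\dots$. Write $N_m=1+g+\dots+g^{m-1}$. By induction on $m$, the logarithm $L_m$ of $F_m$ has $i$th coefficient $g^m\ell_i$ for $i<n$, and $n$th coefficient $g^m\ell'-N_mc/3$. The $n$th Hazewinkel generator of $F_1$ is $-c$, so $c\in B$.

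Each $L_m$ is $L_0$ composed with a power series over $B$. The same holds for the series $3x$, because $L_0(3x)/3$ is an invertible series over $B$. Taking a formal sum, we find that $L_0+L_3+L_6-3x$ is $L_0$ composed with a series over $B$, so its leading coefficient lies in $B$. All of its coefficients below $x^{3^n}$ vanish by \eqref{eq:logs}. With $D=N_3+N_6$, we conclude that
$$e:=\tr\ell'-Dc/3\in B.$$

Now $(g-1)D=\tr-3$, so
$$\tr s=(g-1)\tr\ell'-\tr c/3=(g-1)e-c.$$
This is an $H$-invariant element of $B_w$ with $w=(3^n-1)/2\equiv1\pmod 3$. By Lemma \ref{lem:tateB} we may choose $t_n\in B$ with $\tr t_n=c-(g-1)e$. For $n=1$ we have $c=e=0$, and we choose $t_1=r_0$. Put $v_n=-e-Dt_n$ and $\ell_n=\ell'+v_n/3$. Then
$$(g-1)v_n=3t_n-c,\qquad\tr v_n=-3e-Dc,$$
and these are the second and third equations of \eqref{eq:logs}.
\end{proof}

Since $B$ is torsion-free, strict isomorphisms are unique. So $\psi$ defines an action of $G$ on the formal group $F$, lifting the action on $B$.

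\subsection{Identification with Lubin--Tate theory}
Let $\kk$ be algebraically closed of characteristic $3$, and let $W=W(\kk)$. Define $\widehat B$ by inverting the $r_i$ in $W\otimes B$ and completing each degree at
$$\mm=(3,\ r_1/r_0-1,\ \dots,\ r_5/r_0-1).$$
This ideal contains every $r_i/r_0-1$ and is $G$-stable. The ring $\widehat B_0$ is a power series ring over $W$ in five variables. Adjoin a square root $u$ of $r_0$, and let $gu/u$ be the square root of $r_1/r_0$ that is congruent to $1$. Rescaling the coordinate by $u$ turns $F$ into a formal group law $F^u$ over $\widehat B_0$. Let $\Gamma$ be its reduction modulo $\mm$. The map $\psi$ reduces to an automorphism $\bar\psi=x+x^3+\cdots$ of $\Gamma$ with $\bar\psi^9=1$.

\begin{prop}\label{prop:universal}
The law $\Gamma$ has height $6$, the automorphism $\bar\psi$ has order $9$, and $F^u$ is a universal deformation of $\Gamma$.
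\end{prop}
\begin{proof}
The endomorphisms of the additive formal group form a domain of characteristic $3$, in which $\bar\psi^9=1$ would force $\bar\psi=1$. So $\Gamma$ has finite height $h$. Normalize the valuation on its endomorphism ring so that $3$ has valuation $1$. Then $\bar\psi-1$ has valuation $1/h$. Hence either $\bar\psi$ has order $3$ and $h=2$, or $\bar\psi$ has order $9$ and $h=6$.

Consider the map from the $5$-dimensional tangent space of $\widehat B_0/3$ to the $(h-1)$-dimensional space of deformations of $\Gamma$ over $\kk[\epsilon]$ \cite{LT}. Its kernel is $G$-stable. If the kernel is nonzero, then it contains a nonzero $G$-fixed vector $\xi:\widehat B_0\to\kk[\epsilon]$, because $G$ is a $3$-group. We have $\xi(r_{i+1}/r_i)=1+c\epsilon$ for a constant $c\neq0$ independent of $i$. Since $\xi g=\xi$, the map $\psi$ induces an automorphism of $\xi_*F^u$, with linear coefficient $\xi(u/gu)=1-c\epsilon/2$. But $\xi_*F^u$ is a trivial deformation, and all automorphisms of a trivial deformation of finite height are constant. This is a contradiction.

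So the tangent map is injective. Therefore $h=6$, the tangent map is bijective, and the classifying map is an isomorphism of power series rings.
\end{proof}

By the Goerss--Hopkins--Miller theorem \cite{GH}, $G\times\{\pm1\}$ acts on $E(\kk,\Gamma)$ by $E_\infty$-ring maps, and $\pi_*E=\widehat B$ as a ring with $G$-action. The orientation with formal group law $F$ is fixed by $-1$, so it gives $f:BP\to E^0$. The classes $t_i(f,g^mf)$ are the coefficients of the strict isomorphism $g^m_*F\to F$. In particular $t_1(f,gf)=r_0$.

\begin{rmk}\label{rmk:reduce}
It suffices to prove Theorems \ref{thm:gap-intro} and \ref{thm:period-intro} for this $E$, and we use it from now on. Indeed, over an algebraically closed field there is one formal group of height $6$. Its cyclic automorphism groups of order $9$ are all conjugate, by the Skolem--Noether theorem and the fact that $\zeta_9-1$ is a uniformizer of the division algebra. For general $\kk$, the spectrum $E(\bar\kk,\Gamma)$ is the completed base change of $E(\kk,\Gamma)$ along the map of spherical Witt vectors. So every $\kk$-linear map $\bar\kk\to\kk$ lifts to an equivariant module map $E(\bar\kk,\Gamma)\to E(\kk,\Gamma)$. A retraction transports the vanishing statements, and a suitable linear map carries a given unit to a unit.
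\end{rmk}

\subsection{Tate cohomology}
Let $K$ be the degreewise completion of $\kk[\delta_0^{\pm1},\delta_1^{\pm1},\delta_2^{\pm1}]$ at the ideal $(\delta_1/\delta_0-1,\ \delta_2/\delta_0-1)$, and let $K_d$ be its part of degree $d$ in the $\delta_i$. It is a graded regular local ring of dimension $2$.

\begin{lemma}\label{lem:tateE}
We have $\HH^*(H;\pi_*E)=K[y^{\pm1}]\otimes\Lambda(a_0,a_1,a_2)$, where $Q$ fixes $y$ and permutes the $\delta_i$ and the $a_i$. The following $Q$-modules are cohomologically trivial: $K_d$ for $3\nmid d$, the quotient $K_0/\kk$, and $K_d\otimes\Lambda^e$ for $e=1,2$.
\end{lemma}
\begin{proof}
Localization inverts the invariant element $\prod r_i$. Completion is flat base change along the completion of the Noetherian ring of $G$-invariants of degree $0$. Both commute with Tate cohomology, so the first claim follows from Lemma \ref{lem:tateB}. Before completion, $Q$ permutes the monomials in the $\delta_i$ freely, apart from the powers of $\delta_0\delta_1\delta_2$. It also acts freely on $\Lambda^1$ and $\Lambda^2$. This gives the second claim.
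\end{proof}

\section{The subgroup of order three}\label{sec:H}

We now study the tower $T^w=(E^w)^{tH}$, on which $Q$ acts. Its spectral sequence has
$$\EE_1^{n,w}=\HH^{4w-n}(H;\pi_{4w}E).$$
Define the \emph{excess} of the bidegree $(n,w)$ to be $3n-4w$. The generators have the following degrees.
$$\begin{array}{c|ccc}
&y^{-1}&\delta_i&a_i\\\hline
(n,w)&(2,0)&(4,3)&(1,1)\\
\text{excess}&6&0&-1
\end{array}$$
Thus $y^{-m}K\otimes\Lambda^e$ has excess $6m-e$, and the excess determines $m$ and $e$. The stem has the parity of $e$. The differential $d_j$ lowers excess by $4j+3$.

\subsection{Permanent cycles from norms}
Reducing $\varphi_H$ modulo $\tau$ gives a ring map
$$\bar\varphi:\pi_*E\to K,\qquad x\in\pi_{4w}E\ \mapsto\ y^{4w}[x\cdot\gamma x\cdot\gamma^2x].$$
It sends $r_i$ to $\delta_i$ and induces the Frobenius of $\kk$. So it is local and surjective. Put $\delta^{(i)}=\bar\varphi(t_i(f,\gamma f))$ and $k_i=(3^i-1)/2$.

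\begin{lemma}\label{lem:delta}
\begin{enumerate}
\item Every element of $K$ lifts to $A$.
\item The elements $\delta^{(1)},\delta^{(2)}$ generate the maximal ideal of $K$, and $\delta^{(3)}$ is a unit.
\item The class $\delta^{(i)}$ is zero on $\EE_{3k_i+1}$, and $\tau^{39}=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) holds because $\bar\varphi$ is surjective.

Since $\bar\varphi\gamma=\bar\varphi$, the series $\chi=\sum^F\delta^{(i)}x^{3^i}$ is an automorphism of $\bar\varphi_*F$. It has order $3$ and $K$ is a domain, so $(\chi-1)^2=-3\chi$. Modulo the maximal ideal this shows that $\chi-1$ has height $3$. So $\delta^{(1)},\delta^{(2)}$ are nonunits and $\delta^{(3)}$ is a unit. Modulo $(\delta^{(1)},\delta^{(2)})$ the same equation shows that the $3$-series begins in degree $3^6$. This ideal therefore contains the images of $v_1,\dots,v_5$, which generate the maximal ideal by Proposition \ref{prop:universal}.

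The class $\varphi_H(t_i(f,\gamma f))$ has weight $3k_i$, and it maps to zero in $\pi_*T^0$ by Lemma \ref{lem:t}. For $i=3$ it is a unit of $A$. This proves (3).
\end{proof}

\begin{lemma}\label{lem:three}
The element $3-[H]$ of the Burnside ring maps to zero in $\pi_0E^{hH}=\pi_0(E^0)^{hH}$. In particular $3=0$ in $\pi_0T^0$.
\end{lemma}
\begin{proof}
Write $\Tr$ for the transfer from $\pi_{12}E$ to the group of equivariant maps $S^{4\rho_H}\to E$. For $x,x'\in\pi_4E$, the decomposition of $(S^4\oplus S^4)^{\otimes3}$ gives
$$N(x+x')=Nx+Nx'+\Tr(x\cdot\gamma x\cdot\gamma^2x'+x\cdot\gamma x'\cdot\gamma^2x').$$
Taking $x'=-x$ gives $N(-x)=-Nx$. We also have $N(\gamma x)=Nx$, since the action of $\gamma$ on $S^{4\rho_H}$ is equivariantly homotopic to the identity. Apply the formula to $r_0+r_3=-r_6$. The transferred term is $r_0^2r_3+r_0^2r_6=-r_0^3$, so $3Nr_0=\Tr(r_0^3)$. Since
$$r_0^3-r_0r_3r_6=(\gamma-1)(r_0^2r_6),$$
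this equals $\Tr(r_0r_3r_6)=[H]\cdot Nr_0$. Finally $Nr_0$ is invertible, because its underlying class is.
\end{proof}

\subsection{The exterior generators}
In this subsection we map finite genuine $H$-spectra into $E^0$. Such a map $X\to E^0$ induces a map $\Phi^HX\to T^0$ from the geometric fixed points.

The sphere $S^{2\lambda}$ is built from $S^0$ by attaching one free cell in each of the dimensions $1,2,3,4$. Let $Z$ be its $3$-skeleton, and let $\iota:S^3\to Z$ be the attaching map of one underlying $4$-cell. Nonequivariantly $Z$ is a sum of two $3$-spheres, and $H_3(Z)=\Z[H]/(\tr)$ is generated by $\iota$.

\begin{lemma}\label{lem:alpha}
The map $3-[H]:S^0\to S^0$ extends to a map $\til\alpha:Z\to S^0$, and $\til\alpha\iota=\pm\alpha_1$.
\end{lemma}
\begin{proof}
The extension exists because $3-[H]$ has underlying degree $0$ and $\pi_1S=\pi_2S=0$. If $\til\alpha\iota\in\pi_3S=\Z/3$ were zero, then $\til\alpha$ would extend over $S^{2\lambda}$. Let $M$ be the mod $3$ Borel cohomology of the cofiber of this extension. It is free over $H^*(BH;\F_3)=\Lambda(x)[y]$, where $\beta x=y$, on classes $e_0$ and $e_5$ of degrees $0$ and $5$. The geometric fixed points of the cofiber are $S/3$. By the localization theorem, $M$ embeds in $\Lambda(x)[y^{\pm1}]\{s_0,s_1\}$ with $\beta s_0=s_1$, compatibly with Steenrod operations.

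Write $e_0=s_0+cxy^{-1}s_1$. Then $\beta e_0=(1+c)s_1$ is a multiple of $xe_0=xs_0$, so $c=-1$. But then $P^1e_0=xys_1$ is not a multiple of $y^2e_0$, which spans $M$ in degree $4$. This is a contradiction.
\end{proof}

\begin{prop}\label{prop:a}
There is a class $\til a\in\pi_1T^1$ with the following properties.
\begin{enumerate}
\item The reductions of $\til a,g\til a,g^2\til a$ form a $K_0$-basis of $K_0\otimes\Lambda^1$.
\item The sum $\til a+g\til a+g^2\til a$ maps to zero in $\pi_1T^0$.
\item The image of $\til a$ in $\pi_1T^0$ is killed by $\varphi_Q:\tau_{\geq0}T^0\to(\tau_{\geq0}T^0)^{tQ}$.
\end{enumerate}
\end{prop}
\begin{proof}
The composite of $\til\alpha$ with the unit of $E^0$ is null on $S^0\subset Z$ by Lemma \ref{lem:three}. It is therefore null on $Z$, since $\pi_iE^0=0$ for $1\leq i\leq3$. So the unit extends to an $H$-map $\til f:Y\to E^0$, where $Y$ is the cofiber of $\til\alpha$. The map $g\til f$ is another extension. The difference $g\til f-\til f$ factors through a map $\Sigma Z\to E^0$, which lifts to $\til r:\Sigma Z\to E^1$ by connectivity. Define $\til a$ to be the induced map $S^1=\Phi^H\Sigma Z\to T^1$.

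The inclusion $S^1\to\Sigma Z$ represents a generator of $\HH^3(H;H_4(\Sigma Z))$. So $\til a$ reduces to $\pm y^2[r']$, where $r'=\til r\circ\Sigma\iota$. By Lemma \ref{lem:alpha}, $r'$ is the difference $gf_1-f_1$ for some extension $f_1$ of the unit over the cone on $\alpha_1$. The restriction of $f$ to the $4$-skeleton of $BP$ is one such extension, and any other differs from it by some $s\in\pi_4E$. Hence $r'=\pm r_0+(g-1)s$ is a unit. Write $[r']=\sum c_i[r_i]$ with $c_i\in K_0$. Reducing the coefficients modulo $\mm$ shows that $\sum c_i$ is a unit. An element of $\kk[Q]$ with nonzero augmentation is invertible, so (1) follows from Nakayama's lemma.

On geometric fixed points, $\til f$ gives a map $h:S/3\to T^0$. The difference $gh-h$ is the pinch map $S/3\to S^1$ followed by $\tau\til a$. Precomposition with the pinch map is injective on $\pi_1$ of any spectrum whose homotopy is killed by $3$. Now (2) follows from $g^3h\simeq h$, and (3) follows from $\varphi_Qgh\simeq\varphi_Qh$.
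\end{proof}

From now on $a_i$ denotes the reduction of $g^i\til a$. Lemma \ref{lem:tateE} remains true with this basis, and all of $K\otimes\Lambda(a_0,a_1,a_2)$ consists of permanent cycles.

\subsection{The differentials}

\begin{prop}\label{prop:diffs}
The class $y^{-27}$ is a permanent cycle. If a nonzero differential has source in $y^{-m}K\otimes\Lambda$ and target in $y^{-m'}K\otimes\Lambda$, then $\lfloor m/27\rfloor=\lfloor m'/27\rfloor$.
\end{prop}
\begin{proof}
We argue in three stages $i=1,2,3$. At stage $i$ put
$$q=3^{i-1},\qquad k=k_i=(3q-1)/2,\qquad z=y^{-q},\qquad K^{(i)}=K/(\delta^{(1)},\dots,\delta^{(i-1)}).$$
If the spectral sequence becomes zero, we stop. Otherwise we assume inductively that
\begin{equation}\label{eq:page}
\EE_{2k_{i-1}+1}=K^{(i)}[z^{\pm1}]\otimes\Lambda_i,
\end{equation}
where $\Lambda_i$ is exterior on $4-i$ classes of excess $-1$, and $K^{(i)}\otimes\Lambda_i$ is a quotient of $K\otimes\Lambda$. This holds for $i=1$. By Lemma \ref{lem:delta}, $\delta^{(i)}$ is nonzero on this page and must be hit by some $d_j$ with $j\leq3k$.

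The class $z$ has excess $6q=4k+2$, and \eqref{eq:page} has no classes of excess strictly between $0$ and $6q-3$. So $d_j$ vanishes on \eqref{eq:page} for $j<k$, and
$$\omega:=d_kz\in K^{(i)}\otimes\Lambda_i^1.$$

\emph{Step 1: the class $\omega$ is part of a basis.} For $i=1$, Proposition \ref{prop:a}(2) says that $a_0+a_1+a_2$ is a multiple of $\omega$, which proves the claim.

For $i\geq2$, the classes of odd stem have excess $6ql-1$ with $l\in\Z$. The source of the differential hitting $\delta^{(i)}$ has odd stem and excess $4j+3\leq18q-3$. This forces $l=2$ and $j=2k$. Also $d_jz$ can only be nonzero when $4j+3=6q(1-l)+1$, which requires $1-l$ to be odd. So if $\omega=0$, the next possible differential is $d_{3k+1}$, and $\delta^{(i)}$ is not hit in time. Thus $\omega\neq0$. This proves the claim for $i=3$, since $K^{(3)}$ is a graded field.

For $i=2$, the ring $K^{(2)}$ is a graded discrete valuation ring with uniformizer $\delta^{(2)}$, and $k=4$. Write $\omega=c\omega_0$, where $\omega_0$ is part of a basis. The $d_4$-cycles of excess $12q-1$ are the multiples of $z^2\omega_0$, and no differential before $d_8$ enters $K^{(2)}$. We claim that $z^2\omega_0$ survives to $\EE_8$ and that $d_8(z^2\omega_0)$ is divisible by $c^2$. Then $c^2$ divides $\delta^{(2)}$, so $c$ is a unit.

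To prove this, lift $c$ and $\omega_0$ to $\til c,\til\omega_0\in A$, and lift $z$ to $\til z\in\pi_6T^{0,4}$. The element $x=\partial\til z-\til c\,\til\omega_0\in A_{5,4}$ reduces to zero on $\EE_4=\EE_3$. So it is congruent modulo $\tau$ to the boundary of an element of $\pi_6T^{2,2}$. After subtracting that element from $\til z$, we have $x\in\tau A$. If $x\neq0$, write $x=\tau^jx'$ with $j\geq1$ maximal, as in Lemma \ref{lem:torsion}. Then $\EE_{j+1}$ has a nonzero class of excess $-1-4j$. But excess $-5$ does not occur on $\EE_1$. On $\EE_3$ every excess is $0$, $-1$, or $-2$ modulo $18$, which rules out $j=2,3,4$. Hence $x\in\tau^5A$, and Lemma \ref{lem:bracket} proves the claim.

\emph{Step 2: the second differential.} By Step 1,
$$\EE_{k+1}=K^{(i)}[z^{\pm3}]\otimes\Lambda_{i+1}\otimes\Lambda(z^2\omega),$$
where $\Lambda_{i+1}$ is exterior on a complement of $\omega$. Modulo $18q$, every excess on this page is $-e$ or $12q-1-e$ with $0\leq e\leq2$. For $k<j\leq2k$, the differential $d_j$ lowers excess by at least $6q+5$ and at most $12q-1$. So $z^3$ is a cycle for all these differentials, and the only possible differential on a generator is
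$$d_{2k}(z^2\omega)=c'\in K^{(i)}.$$
The only positive excess at most $18q-3$ that occurs and is congruent to $3$ modulo $4$ is $12q-1$. So $c'$ divides $\delta^{(i)}$. If $c'$ is a unit, as it is for $i=3$, then the next page is zero. Otherwise $c'$ and the regular parameter $\delta^{(i)}$ generate the same ideal, and we obtain \eqref{eq:page} for $i+1$.

The differentials at stage $i$ are linear over $z^{\pm3}$ and are determined by $z\mapsto\omega$ and $z^2\omega\mapsto c'$. They therefore preserve $\lfloor m/3q\rfloor$. Since $3q$ divides $27$, the proposition follows.
\end{proof}

\begin{cor}\label{cor:band}
We have $\pi_nT^w=0$ whenever $-12\leq3n-4w\leq-4$.
\end{cor}
\begin{proof}
Write a nonzero element as $\tau^jx'$, where $\bar x'$ is hit by $d_k$ with $k>j$. The target of this differential has excess $3n-4w-4j\leq-4$, so $m'<0$. Its source has excess $3n-4w+4(k-j)+3\geq-5$, so $m\geq0$. This contradicts Proposition \ref{prop:diffs}.
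\end{proof}

\section{Gap and periodicity statements}\label{sec:statements}

\subsection{The second tower}
For $w\geq0$ let $P^w=\tau_{\geq w}T^w$ and $U^w=(P^w)^{tQ}$. Both are filtered $E_\infty$-rings, which we extend by constants to $w<0$. Let $c(w)$ be the least $n$ with $3n-4w\geq-3$. The classes in $\pi_*T^{w,1}$ with $m\geq0$ are exactly those of stem at least $c(w)$.

\begin{lemma}\label{lem:layers}
We have $P^{0,1}=\tau_{\geq0}T^{0,1}$, and $P^{w,1}=\tau_{\geq c(w)}T^{w,1}$ for $1\leq w\leq8$. Moreover $P^9=\tau_{\geq11}T^9$, and $\pi_{-1}T^0\cong K_{-1}a_0a_1a_2$ is a cohomologically trivial $Q$-module.
\end{lemma}
\begin{proof}
If $c(w)-1\leq n<c(w+1)$, then $(n,w+1)$ has excess between $-10$ and $-4$. So $\pi_nT^{w+1}=0$ by Corollary \ref{cor:band}. The long exact sequence now gives cofiber sequences
$$\tau_{\geq c(w+1)}T^{w+1}\to\tau_{\geq c(w)}T^w\to\tau_{\geq c(w)}T^{w,1}.$$
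The same corollary gives $P^w=\tau_{\geq c(w)}T^w$ for $1\leq w\leq9$, and $c(9)=11$. Finally $c(0)=-1$ and $c(1)=1$, so the sequence for $w=0$ computes both $P^{0,1}$ and $\pi_{-1}T^0$. The last claim is Lemma \ref{lem:tateE}.
\end{proof}

Let $\lambda'$ be the rotation representation of $Q$, and let $b\in H^2(Q;\Z)$ be its Euler class, in stem $-2$. Put $\nu=\varphi_Q(\til a)\in\pi_1U^3$.

\begin{lemma}\label{lem:Ulayers}
We have $\pi_*U^{0,1}=\kk[b^{\pm1}]$ and $\pi_*U^{3,1}=\kk[b^{\pm1}]\cdot\bar\nu$. For the other $w$ with $0\leq w\leq8$ we have $U^{w,1}=0$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:layers}, the nonzero homotopy groups of $P^{w,1}$ have the form $y^{-m}K_d\otimes\Lambda^e$ with $3d+e=w$ and $m\geq0$. By Lemma \ref{lem:tateE}, these are cohomologically trivial unless $d=0$ and $e\in\{0,3\}$. This proves the vanishing.

Write $W$ also for its Eilenberg--Mac\,Lane spectrum, and let $J=\tau_{\geq0}W^{tH}$. The cofiber sequence $W_{hH}\to W\to J$ and the Tate orbit lemma give $\pi_*J^{tQ}=\pi_*W^{tQ}=\kk[b^{\pm1}]$. The unit and the norm $N\til a$ give $Q$-maps
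$$J\to P^{0,1},\qquad S^{\rho_Q}\otimes J\to P^{3,1}.$$
They are injective on homotopy, with images $\kk[y^{-1}]$ and $\kk[y^{-1}]a_0a_1a_2$. Their cokernels are cohomologically trivial by Lemma \ref{lem:tateE}. So both maps become equivalences after applying $(-)^{tQ}$.
\end{proof}

\begin{lemma}\label{lem:U9}
The module $\pi_*U^9$ is free over $\pi_*U^0$ on a class of degree $4$, and the map $\pi_*U^9\to\pi_*U^0$ is zero.
\end{lemma}
\begin{proof}
The class $\til\delta=\varphi_H(r_0)\in\pi_4T^3$ is a unit of $A$. Multiplication by its norm is therefore a $Q$-equivalence $S^{4\rho_Q}\otimes T^0\simeq T^9$. It restricts to a map $S^{4\rho_Q}\otimes P^0\to P^9$. By Lemma \ref{lem:layers}, the only homotopy group of the cofiber is $\pi_{11}T^9\cong\pi_{-1}T^0$, which is cohomologically trivial. So $\pi_*U^9$ is free on $\varphi_Q(\til\delta)$.

The image of this generator in $\pi_4U^0$ is $\phi(r_0)$, where $\phi=\varphi_Q\varphi_H:E^0\to P^0\to U^0$. By Section \ref{sec:norms} we have $\phi g\simeq\varphi_Qg\varphi_H\simeq\phi$. Since $r_0=t_1(f,gf)$, Lemma \ref{lem:t} gives $\phi(r_0)=0$.
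\end{proof}

\begin{prop}\label{prop:U}
The map $U^0\to U^{0,1}$ identifies $\pi_*U^0$ with $\kk[b^{\pm3}]$.
\end{prop}
\begin{proof}
By Lemma \ref{lem:U9} there are short exact sequences of $\pi_0U^0$-modules
\begin{equation}\label{eq:ses}
0\to\pi_nU^0\to\pi_nU^{0,9}\to\pi_{n-5}U^0\to0.
\end{equation}
We compute the middle term using the spectral sequence of $U^\bullet$. The elements of $\kk$ are permanent cycles, since $\phi$ carries $W\subseteq\pi_0E$ onto $\kk$ by the ninth power map. By Proposition \ref{prop:a}(3), $\nu$ maps to zero in $\pi_1U^0$, so $\bar\nu$ is hit by a differential. By Lemma \ref{lem:Ulayers} the only possibility is
$$d_3(b^{-1})=\kappa\bar\nu,\qquad\kappa\in\kk^\times.$$
The Leibniz rule gives $d_3(b^{-l})=l\kappa b^{1-l}\bar\nu$. So $\pi_nU^{0,9}$ is $\kk$ for $n\equiv0,5\pmod6$ and is zero otherwise. The groups with $n\equiv0$ are spanned by powers of $b^3$.

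By \eqref{eq:ses}, $\pi_nU^0=0$ for $n\equiv1,2,3,4\pmod6$. For $n\equiv0$ the last term of \eqref{eq:ses} is then zero, so $\pi_nU^0=\kk$. For $n\equiv5$ the second map of \eqref{eq:ses} is a surjection of one-dimensional $\kk$-vector spaces, so $\pi_nU^0=0$.
\end{proof}

\subsection{The gap}

\begin{thm}\label{thm:gap}
We have $\pi_{-2}E^{hG}=0=\pi_{-3}E^{hG}$ and $\pi_{-1}E^{hG}\cong(K_{-1})^Q\neq0$. The group $\pi_{-4}E^{hG}$ is rationally nonzero.
\end{thm}
\begin{proof}
Since $(E^0)_{hH}$ is connective, $\pi_n(E^0)^{hH}=\pi_nT^0$ for $n<0$. These groups vanish for $n=-2,-3$ by Corollary \ref{cor:band}. Let $R=\tau_{\geq-1}((E^0)^{hH})$. The cofiber of $E^0\to E$ has homotopy in degrees at most $-4$, so the same is true of the cofiber of $R\to E^{hH}$. Therefore
$$\pi_nE^{hG}=\pi_nR^{hQ}\qquad\text{for }n\geq-3.$$

There is a cofiber sequence $(E^0)_{hH}\to R\to\tau_{\geq-1}T^0$. The Tate orbit lemma and Lemma \ref{lem:layers} give
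$$R^{tQ}\simeq(\tau_{\geq-1}T^0)^{tQ}\simeq U^0.$$
The fiber $R_{hQ}$ of $R^{hQ}\to R^{tQ}$ has homotopy in degrees at least $-1$. So $\pi_nE^{hG}=\pi_nU^0$ for $n=-2,-3$, and these groups are zero by Proposition \ref{prop:U}.

Since $\pi_{-1}U^0=0$, the map $(K_{-1})_Q=\pi_{-1}R_{hQ}\to\pi_{-1}R^{hQ}$ is onto. Its composite with the map to $(\pi_{-1}R)^Q$ is the algebraic norm map, which is an isomorphism by cohomological triviality. This computes $\pi_{-1}E^{hG}$. For $\pi_{-4}$, see Remark \ref{rmk:sign}.
\end{proof}

\subsection{Periodicity}
Call a virtual real representation $V$ of a subgroup of $G$ a \emph{period} if there is an equivariant map $S^V\to E$ whose underlying class is a unit. The periods of a given subgroup form a group. By taking norms, we see that a representation induced from a period is a period.

\begin{thm}\label{thm:period}
There is a unit in $\pi_{972}E^{hG}$.
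\end{thm}
\begin{proof}
Let $\mu$ be the representation of $G$ induced from $\lambda$, so that $\rho_G=1+\lambda'+\mu$. The unit $r_0$ gives the period $4\rho_G$.

By Proposition \ref{prop:diffs}, $y^{-27}$ lifts to $\pi_{54}T^0=\pi_{54}(S^{27\lambda}\otimes E^0)^{tH}$. The homotopy orbits of $S^{27\lambda}\otimes E^0$ are $54$-connective, so this class lifts to an $H$-map $S^{54}\to S^{27\lambda}\otimes E^0$. Its underlying class in $\pi_0E$ represents $1\in\HH^0(H;\pi_0E)$, and so is a unit. Inducing to $G$ gives the period $54+54\lambda'-27\mu$.

Let $R'=\tau_{\geq0}((E^0)^{hH})$. As in the proof of Theorem \ref{thm:gap}, $(R')^{tQ}\simeq U^0$. The class $b^{-3}\in\pi_6U^0$ lifts, by the same connectivity argument, to a $Q$-map $S^6\to S^{3\lambda'}\otimes R'$. Mapping $R'$ to its residue field $\kk$ shows that the underlying class is a unit. So $6-3\lambda'$ is a period. Finally,
\[27(4+4\lambda'+4\mu)+4(54+54\lambda'-27\mu)+108(6-3\lambda')=972.\qedhere\]
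\end{proof}

\section{Applications}\label{sec:applications}

\subsection{The Kervaire classes}
Let $t=4\cdot3^{j+1}$, and let $b_j\in\Ext^{2,t}$ be the Kervaire class in the mod $3$ Adams spectral sequence. The detection theorem of Belmont and Ray \cite{BR} says that every element of $\Ext^{2,t}_{BP_*BP}(BP_*,BP_*)$ with Thom reduction $b_j$ has nonzero image in $H^2(G;\pi_tE)$. They work over $\F_{3^6}$, and the statement is unaffected by extending the field.

Suppose $b_j$ detects $\theta\in\pi_{t-2}S$. Then $\theta$ has Adams--Novikov filtration at most $2$, and exactly $2$ by parity. Its representative has Thom reduction $b_j$. A class in $H^2(G;\pi_tE)$ cannot be hit in the homotopy fixed point spectral sequence, whose differentials have length at least $5$. So $\theta$ has nonzero image in $\pi_{t-2}E^{hG}$. This recovers the nonexistence half of \cite{OAI}.

\begin{cor}\label{cor:kervaire}
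For $j\geq4$, the class $b_j$ does not survive the mod $3$ Adams spectral sequence.
\end{cor}
\begin{proof}
Here $972$ divides $t$. Combine Theorems \ref{thm:gap} and \ref{thm:period}.
\end{proof}

In the other direction, the gap turns the existence half of \cite{OAI} into a lower bound on the period. This is the only statement in the paper that depends on that preprint.

\begin{cor}
Given that $b_3$ survives, the degrees of the homogeneous units of $\pi_*E^{hG}$ are exactly the multiples of $972$.
\end{cor}
\begin{proof}
These degrees form a subgroup of $4\Z$ containing $972=4\cdot3^5$. Any larger such subgroup contains $324$. A unit in degree $324$ would give $\pi_{322}E^{hG}\cong\pi_{-2}E^{hG}=0$, whereas $b_3$ gives a nonzero element of this group.
\end{proof}

\end{document}
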